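\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newcommand{\rr}[1]{\mathbf R^{#1}}
\newcommand{\cc}[1]{\mathbf C^{#1}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[2]{\Vert #1\Vert _{#2}}
\newcommand{\nmm}[1]{\Vert #1\Vert }
\newcommand{\op}{\operatorname{Op}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\me}{\widetilde \alpha }
\newcommand{\ep}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\cdo}{\, \cdot \, }

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Trace ideals for FIO of arbitrary corank]{Trace ideals and $L^2$ estimates for Fourier integral operators with singularities of arbitrary corank}
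\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $L^2$ and Schatten-von Neumann estimates for Fourier integral operators with degenerate phase functions, in all dimensions and for all coranks. The rate of decay is bounded from below by an algebraic invariant of the phase, and for complex polynomial phases this invariant gives the rate exactly. We deduce an estimate with optimal exponent in terms of the log canonical threshold of one projection of the canonical relation. We also find the exact rate for weighted homogeneous phases with finite projections, and for almost all homogeneous polynomial phases.
\end{abstract}

\maketitle

\section{Introduction}\label{sec0}

Our purpose in this paper is to estimate Fourier integral operators when no non-degeneracy condition is imposed on the phase function. After standard reductions one has to consider operators of the form
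\begin{equation}\label{fintop}
\op _{\lambda \fy}(a)f(x)=\int _{\rr {n_2}}a(x,y)e^{i\lambda \fy (x,y)}f(y)\, dy,\qquad x\in \rr {n_1},\quad \lambda \ge 1,
\end{equation}
where $\fy$ is smooth and real-valued and $a$ has compact support. The problem is to decide how fast their norms on $L^2$ decay as $\lambda \to \infty$. We attach an algebraic invariant to $\fy$ which controls this decay, and we use it to obtain explicit estimates with optimal exponents. There are no restrictions on the dimensions or on the corank of $\fy ''_{x,y}$.

If $n_1=n_2=n$ and $\det \fy ''_{x,y}\neq 0$, then the norm is $O(\lambda ^{-n/2})$, by a theorem of H\"ormander \cite{H1}. Boulkhemair \cite{Bu} extended the non-degenerate theory to amplitudes in the Sj\"ostrand class $M^{\infty ,1}$ and to phases of low regularity. Toft, Concetti and Garello \cite{TCG} carried it further, to weighted modulation spaces and to the Schatten-von Neumann classes $\mathscr I_p$. For $p>2$ these results depend on a lower bound for the determinant. Such a bound fails for many operators in scattering theory and integral geometry.

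For degenerate phases, the case $n_1=n_2=1$ was settled by Phong and Stein \cite{PS}, Rychkov \cite{Ry} and Greenblatt \cite{Gr}. In higher dimensions the results are usually expressed through the two projections
$$
\pi _1(x,y)=(x,\fy '_x(x,y))\quad \text{and}\quad \pi _2(x,y)=(y,-\fy '_y(x,y))
$$
of the canonical relation, and most of them concern corank one. If both projections are folds, then the norm is $O(\lambda ^{-n/2+1/6})$, by Melrose and Taylor \cite{MT} and Pan and Sogge \cite{PaS}. If $\pi _1$ has corank one and type $r\le 3$, and $\pi _2$ is arbitrary, then Greenleaf and Seeger \cite{GS1,GS2,GS3} obtained the bound $O(\lambda ^{-n/2+r/(2r+2)})$. They conjectured it for all $r$ in \cite[Section 4]{GS4}. (See also Comech \cite{Co}.) Beyond corank one, optimal exponents seem to be known only for special classes of phases. Greenleaf, Pramanik and Tang \cite{GPT} found them for generic homogeneous polynomials when $n_1=n_2=2$, and in other dimensions when the degree is large. For operators in $2+1$ variables we refer to \cite{Ta,LT,Xu}, and for global estimates with quasi-homogeneous phases to \cite{KK}.

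We now describe our results. The \emph{log canonical threshold} $\lct (g)$ of a holomorphic map $g$ is the supremum of all $c$ such that $|g|^{-2c}$ is integrable near the origin. For smooth maps it is defined by means of Taylor polynomials. For $X_0=(x_0,y_0)$ we set
\begin{equation}\label{gammadef}
\gamma (\fy ,X_0)=\lct (g),\qquad g(y)=\fy '_x(x_0,y_0+y)-\fy '_x(x_0,y_0).
\end{equation}
This number measures the singularity of one fibre of $\pi _1$. In Theorem \ref{onesided} we prove, for \emph{every} smooth phase function, that
\begin{equation}\label{intro1}
\nmm {\op _{\lambda \fy}(a)}\le C_\ep \lambda ^{-\gamma /2+\ep}\nm a{M^{\infty ,1}}
\quad \text{if}\quad \gamma (\fy ,\cdo )\ge \gamma \ \text{on}\ \supp a .
\end{equation}
In particular, if $n_1=n_2=n$ and $\pi _1$ has corank $\kappa$ and local multiplicity $\mu$, then the exponent $-n/2$ increases by at most
$$
\frac \kappa 2\big (1-\mu ^{-1/\kappa}\big )+\ep .
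$$
For $\kappa =1$ and $\mu =r+1$ this is the exponent of Greenleaf and Seeger, up to $\ep$. The threshold has to be computed in the complex domain: the corresponding statement with real sublevel sets is false (Remark \ref{realfails}).

In Theorem \ref{twosided} we use both projections. Let $n_1=n_2=n$, and let the principal part $\fy _0$ of $\fy$ be weighted homogeneous of degree one, with weights $w_1,\dots ,w_{2n}$. If the maps $(\fy _0)'_x(0,\cdo )$ and $(\fy _0)'_y(\cdo ,0)$ have no complex zeros except the origin, then the exact rate of decay is $(w_1+\cdots +w_{2n})/2$. One special case is an analogue of the Melrose--Taylor theorem in corank $\kappa$, with $\kappa /6$ in place of $1/6$.

Both results come from a general principle. The $\mathscr I_{2k}$ norm of \eqref{fintop}, raised to the power $2k$, is a scalar oscillatory integral with the phase
\begin{equation}\label{Fk}
F_k^\fy =\sum _{j=1}^k\big (\fy (x_j,y_j)-\fy (x_{j+1},y_j)\big ),\qquad x_{k+1}=x_1 .
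\end{equation}
Let $\me$ denote the minimal exponent of M. Saito, and set
$$
\theta (\fy )=\sup _{k\ge 2}\frac {\me (F_k^\fy )}{2k}.
$$
In Theorem \ref{mainthm} we show that the rate of decay is at least $\theta (\fy )$, and that this estimate is stable under perturbations of the phase. In Theorem \ref{complexthm} we show that if $\fy$ is any complex polynomial, then the operators with phases $\re (\lambda \fy )$, $\lambda \in \mathbf C$, decay exactly at the rate $2\theta (\fy )$. The point of the invariant is that it is semicontinuous, by a theorem of Musta\c t\u a and Popa \cite{MP}. Hence $\fy$ may be replaced by a simpler degeneration, and no decomposition of the operator near its singularities is needed.

Iteration of $TT^*$ is a classical device (see e.g. \cite{CNSW}). The link between scalar oscillatory integrals and the complex invariants of the phase goes back to Malgrange \cite{Ma}, and bounding thresholds by degeneration is a standard method in complex geometry \cite{DK,dFEM}. The facts on minimal exponents which we use are deep, and we quote them from the literature. To our knowledge they have not been applied to operator norms before.

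Section \ref{sec3} contains applications. We prove that for almost every homogeneous polynomial of degree $d$, the exact rate of decay is
$$
\frac 12\min \Big (n_1,\ n_2,\ \frac {n_1+n_2}d\Big ).
$$
This determines the generic exponent studied in \cite{GPT} for all dimensions and degrees. We also show that for generic phases, the $\mathscr I_p$ exponents of the non-degenerate theory persist for $2\le p\le 4$, and we derive Sobolev estimates for homogeneous Fourier integral operators.

Our upper bounds contain a factor $\lambda ^\ep$, which cannot be omitted in \eqref{intro1}. We do not claim that $\theta (\fy )$ is the exact rate for every real phase.

\section{Preliminaries}\label{sec1}

Here we collect what is needed about trace ideals, singularities and scalar oscillatory integrals. Throughout, $N=n_1+n_2$ and $X=(x,y)$.

\subsection{Schatten-von Neumann classes and amplitudes}\label{ssec1.1}
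We identify a kernel $K\in L^2(\rr N)$ with its operator from $L^2(\rr {n_2})$ to $L^2(\rr {n_1})$. The norm $\nm K{\mathscr I_p}$ is the $\ell ^p$ norm of the singular values. It decreases with $p$ and is logarithmically convex in $1/p$. It equals $\nm K{L^2}$ for $p=2$, and the operator norm $\nmm K$ for $p=\infty$.

Multiplying $K$ by $e^{i(\scal x\xi +\scal y\eta )}$ does not change the singular values. Fourier inversion therefore gives
\begin{equation}\label{schur}
\nm {bK}{\mathscr I_p}\le C\nm {\widehat b}{L^1}\nm K{\mathscr I_p},\qquad 1\le p\le \infty .
\end{equation}
The quantity $\nm {\widehat b}{L^1}$ is invariant under translations and dilations of $b$. For $b$ supported in a fixed compact set it is at most $C\nm b{C^{N+1}}$, and it is equivalent to $\nm b{M^{\infty ,1}}$ (see e.g. \cite{TCG}). Nothing else about $M^{\infty ,1}$ will be used.

We shall also use a familiar lower bound. Let $a$ be continuous with $a(0)\neq 0$, and let $E_1\times E_2$ be contained in a sufficiently small neighbourhood of the origin. If
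$$
\lambda |\fy (x,y)-\fy (x,0)-\fy (0,y)+\fy (0,0)|\le 1\quad \text{on}\quad E_1\times E_2,
$$
then testing against $e^{-i\lambda \fy (0,y)}$ on $E_2$ and $e^{i\lambda \fy (x,0)}$ on $E_1$ gives
\begin{equation}\label{knapp}
\nmm {\op _{\lambda \fy}(a)}\ge c\, (|E_1|\, |E_2|)^{1/2}.
\end{equation}

\subsection{Log canonical thresholds and minimal exponents}\label{ssec1.2}
Let $g=(g_1,\dots ,g_r)$ be holomorphic near $0\in \cc \nu$. We set $\lct (g)=0$ if $g\equiv 0$, and $\lct (g)=\infty$ if $g(0)\neq 0$. The threshold depends only on the ideal generated by the $g_j$, and it is additive for sums of ideals in disjoint sets of variables. It changes by at most $\nu /L$ when $g$ is changed by terms which vanish to order $L\ge 1$. (See \cite[Section 2]{DK}.)

If $g$ is smooth near $0\in \rr \nu$, we may therefore define $\lct (g)$ as the limit of the thresholds of its Taylor polynomials, regarded as functions on $\cc \nu$. The properties just listed are inherited, and the definition is independent of the coordinates.

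Let $\mathscr P_\nu$ be the space of polynomials $f$ on $\cc \nu$ with $f(0)=0$ and $f'(0)=0$. For $f\in \mathscr P_\nu \setminus 0$, the \emph{Bernstein--Sato polynomial} $b_f$ is the monic polynomial of least degree such that
\begin{equation}\label{BS}
b_f(s)f^s=P(s)f^{s+1},
\end{equation}
where $P(s)$ is a differential operator which is polynomial in $s$ and has holomorphic coefficients near the origin. Its roots are negative rational numbers \cite{Ka}, and one of them is $-1$. The \emph{minimal exponent} $\me (f)$ is the negative of the largest root of
$$
\widetilde b_f(s)=b_f(s)/(s+1)
$$
(see \cite{Sa,MP}). We set $\me (0)=0$. The minimal exponent is unchanged by linear changes of coordinates, by multiplication with non-zero constants, by conjugation of the coefficients, and by adding variables on which $f$ does not depend.

\begin{prop}\label{facts}
Assume that $f\in \mathscr P_\nu$. Then:
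\begin{enumerate}
\item $\me (f|_V)\le \me (f)$ for every linear subspace $V\subseteq \cc \nu$;
\item on every finite-dimensional subspace of $\mathscr P_\nu$, the sets where $\me >t$ are Zariski open;
\item if $f$ vanishes to order $L\ge 2$ at the origin, then $\me (f)\le \nu /L$;
\item if $f(z_1,z_2)=f_1(z_1)+f_2(z_2)$ with $f_j\in \mathscr P_{\nu _j}$, then $\me (f)=\me (f_1)+\me (f_2)$;
\item if $f(u,z)=\sum _ju_jg_j(z)$ and $g(0)=0$, then $\me (f)\ge \lct (g)$;
\item if $f$ is weighted homogeneous of degree one with positive rational weights $w_1,\dots ,w_\nu$, and the origin is its only critical point, then $\me (f)=w_1+\cdots +w_\nu$.
\end{enumerate}
\end{prop}

The assertions (1)--(3) are contained in \cite[Theorem E]{MP}. The assertion (4) is the Thom--Sebastiani theorem for minimal exponents (see \cite{Sa,MSS} and \cite[Section 6]{MP}). By \cite{Mu}, the least of the local minimal exponents of $\sum u_jg_j$ equals the least of the local thresholds of $g$, when $z$ ranges over any smooth variety. Applying this to a small Zariski neighbourhood of $z=0$ gives (5). The formula in (6) is classical (see e.g. \cite{Ya}).

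\begin{lemma}\label{degen}
Assume that $f,f_1\in \mathscr P_\nu$. Then:
\begin{enumerate}
\item $|\me (f)-\me (f_1)|\le \me (f-f_1)$;
\item if the variables are given non-negative rational weights, $f$ has no monomial of weight less than $\omega$, and $f_0$ is its part of weight $\omega$, then $\me (f)\ge \me (f_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $f$ is the restriction of $f_1(z_1)+(f-f_1)(z_2)$ to the diagonal. Hence $\me (f)\le \me (f_1)+\me (f-f_1)$ by Proposition \ref{facts} (1) and (4), and (1) follows by symmetry.

In (2) we may suppose that $f_0\neq 0$ and that the weights $w_l$ are integers. Then
$$
f_\tau (z)=\tau ^{-\omega}f(\tau ^{w_1}z_1,\dots ,\tau ^{w_\nu}z_\nu )
$$
is a polynomial in $\tau$ which equals $f_0$ at $\tau =0$, and $\me (f_\tau )=\me (f)$ for $\tau \neq 0$. Now apply Proposition \ref{facts} (2).
\end{proof}

\subsection{Scalar oscillatory integrals}\label{ssec1.3}
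The next lemma is essentially known (cf. \cite{Ma,Sa}). We include a proof, because it is important for us that the root $-1$ in \eqref{BS} does not contribute.

\begin{lemma}\label{scalarreal}
Assume that $f\in \mathscr P_\nu$ has real coefficients and that $\beta <\me (f)$. Then there is a neighbourhood $U$ of $0\in \rr \nu$ such that
$$
I_A(\lambda )\equiv \int A(z)e^{i\lambda f(z)}\, dz=O(\lambda ^{-\beta}),\qquad \lambda \to +\infty ,
$$
for every $A\in C_0^\infty (U)$.
\end{lemma}

\begin{proof}
We may suppose that $f\neq 0$. Taking $s=-1$ in \eqref{BS} shows that $P(-1)$ annihilates the constants. Thus $P(s)=(s+1)P_0(s)+\sum _lP_l\partial _l$, and division by $s+1$ gives
\begin{equation}\label{redBS}
\widetilde b_f(s)f^s=P_0(s)(f\cdot f^s)+\sum _lP_l\big ((\partial _lf)f^s\big ).
\end{equation}
In a finite sum $\sum _jg_j\, s(s-1)\cdots (s-j+1)f^{s-j}$ with holomorphic $g_j$, the coefficients $g_j$ are unique. Map this sum to $\sum _jg_j(i\lambda )^je^{i\lambda f}$. The map commutes with differential operators in $z$, and it turns multiplication by $s$ into $\vartheta =\lambda \partial _\lambda$. So \eqref{redBS} remains true with $\vartheta$ and $e^{i\lambda f}$ in place of $s$ and $f^s$. Since
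$$
fe^{i\lambda f}=(i\lambda )^{-1}\vartheta e^{i\lambda f}\quad \text{and}\quad (\partial _lf)e^{i\lambda f}=(i\lambda )^{-1}\partial _le^{i\lambda f},
$$
integration by parts yields
\begin{equation}\label{recursion}
\widetilde b_f(\vartheta )I_A=\lambda ^{-1}\sum _j\vartheta ^jI_{A_j},
\end{equation}
with finitely many $A_j\in C_0^\infty (U)$, if $U$ is small.

For small $U$, each $I_A$ has an asymptotic expansion in terms $\lambda ^{-r}(\log \lambda )^j$, $0\le j<\nu$. Here $r$ runs through finitely many arithmetic progressions of positive numbers, which do not depend on $A$ (see \cite{Ma} or \cite[Chapter 6]{AGV}). The expansions may be differentiated termwise, since $I_A'=iI_{fA}$ has an expansion of the same kind.

If all the expansions vanish, there is nothing to prove. Otherwise let $r_0$ be the least exponent which occurs for some $A$, and take such an $A$. The right-hand side of \eqref{recursion} is $O(\lambda ^{-r_0-1/2})$. The leading term on the left then shows that $\widetilde b_f(-r_0)=0$. Hence $r_0\ge \me (f)>\beta$.
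\end{proof}

In the complex domain there is a converse. It rests on the following theorem of Davis, L\H{o}rincz and Yang \cite{DLY}, which answers a question in \cite{MP}. \emph{If $f\in \mathscr P_\nu \setminus 0$ and $U$ is a small ball around $0\in \cc \nu$, then $-\me (f)$ is the largest pole of the meromorphic continuation of $s\mapsto |f|^{2s}/\Gamma (s+1)\in \mathscr D'(U)$.} We need this only for Theorems \ref{complexthm} and \ref{generic}.

\begin{lemma}\label{scalarcomplex}
Assume that $f\in \mathscr P_\nu$, $\beta >0$, and that
$$
J_A(\lambda )\equiv \int _{\cc \nu}A(z)e^{i\re (\lambda f(z))}\, dz=O(|\lambda |^{-\beta}),\qquad \lambda \in \mathbf C,\quad |\lambda |\to \infty ,
$$
for all $A\in C_0^\infty$ supported in some fixed neighbourhood of the origin. Then $\beta \le 2\me (f)$.
\end{lemma}

\begin{proof}
Clearly $f\neq 0$. The formula for the Fourier transform of $|t|^{2s}$ in the plane gives
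$$
\frac 1{\Gamma (s+1)}\int A|f|^{2s}\, dz=\frac {4^s}{\pi \Gamma (-s)}\int _{\mathbf C}|\lambda |^{-2s-2}J_A(\lambda )\, d\lambda
$$
for small negative $s$. The right-hand side is holomorphic for $-\beta /2<\re s<0$. By the theorem just quoted, $-\me (f)$ lies outside this strip.
\end{proof}

\section{Continuity properties of degenerate Fourier integral operators}\label{sec2}

In this section we define the invariant $\theta$, relate it to the decay of \eqref{fintop}, and estimate it under conditions on one or both projections.

\subsection{Notation and the basic invariants}\label{ssec2.1}
Let $\fy$ be either a smooth real function near $X_0\in \rr N$, or a complex polynomial with $X_0\in \cc N$. Let $\fy _{[L]}$ be the Taylor polynomial of degree $L$ of $\fy (X_0+\cdo )$ at the origin.

The expression \eqref{Fk} is linear in $\fy$, and it vanishes for functions of $x$ alone or of $y$ alone. Hence $F_k^{\fy _{[L]}}\in \mathscr P_{kN}$. By Lemma \ref{degen} (1) and Proposition \ref{facts} (3),
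\begin{equation}\label{trunc}
\big |\me (F_k^{\fy _{[L]}})-\me (F_k^{\fy _{[L']}})\big |\le \frac {kN}{L+1},\qquad 1\le L\le L'.
\end{equation}

\begin{defn}\label{thetadef}
For $k\ge 2$ we set
$$
\alpha _k(\fy ,X_0)=\lim _{L\to \infty}\me (F_k^{\fy _{[L]}}),\quad \text{and}\quad
\theta (\fy ,X_0)=\sup _{k\ge 2}\frac {\alpha _k(\fy ,X_0)}{2k}.
$$
For real $\fy$, the \emph{decay exponent} $\delta (\fy ,X_0)$ is the supremum of all $\beta$ for which $X_0$ has a neighbourhood $U$ such that $\nmm {\op _{\lambda \fy}(a)}=O(\lambda ^{-\beta})$ for every $a\in C_0^\infty (U)$. For a complex polynomial, $\delta _{\mathbf C}(\fy ,X_0)$ is defined in the same way, using the operators $\op _{\re (\lambda \fy )}(a)$ from $L^2(\cc {n_2})$ to $L^2(\cc {n_1})$, with $\lambda \in \mathbf C$ and $|\lambda |\to \infty$.
\end{defn}

\subsection{A general trace ideal estimate}\label{ssec2.2}
We write $B_\rho (X_0)$ for the ball with centre $X_0$ and radius $\rho$.

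\begin{thm}\label{mainthm}
Assume that $\fy$ is smooth and real-valued near $X_0$, $k\ge 2$, and that $\beta <\alpha _k(\fy ,X_0)/(2k)$. Then there are $L\in \mathbf N$ and $\rho ,C>0$ such that
\begin{equation}\label{mainest}
\nm {\op _{\lambda \psi}(a)}{\mathscr I_{2k}}\le C\lambda ^{-\beta}\nm a{M^{\infty ,1}},\qquad \lambda \ge 1,
\end{equation}
whenever $\supp a\subseteq B_\rho (X_0)$ and $\psi$ is real-valued with $\nm {\psi -\fy}{C^{L+1}(B_{2\rho}(X_0))}\le \rho$. In particular,
$$
\delta (\fy ,X_0)\ge \theta (\fy ,X_0).
$$
\end{thm}

We first treat polynomials. Uniformity is obtained by regarding their coefficients as additional variables of integration.

\begin{lemma}\label{polyfam}
Let $W$ be the space of real polynomials on $\rr N$ of degree at most $L$. Assume that $Q_0\in W$ and $\beta <\me (F_k^{Q_0})/(2k)$. Then there are $\chi \in C_0^\infty (\rr N)$, equal to one near the origin, and a neighbourhood $W_0$ of $Q_0$, such that
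$$
\nm {\op _{\lambda Q}(\chi )}{\mathscr I_{2k}}\le C\lambda ^{-\beta},\qquad Q\in W_0,\quad \lambda \ge 1.
$$
\end{lemma}

\begin{proof}
Let $M=\dim W$, and choose a positive integer $q$ so large that
$$
2kq\beta +M<q\, \me (F_k^{Q_0}).
$$
Consider the real polynomial
$$
G(R,Z_1,\dots ,Z_q)=\sum _{l=1}^qF_k^{Q_0+R}(Z_l),\qquad R\in W,\quad Z_l\in \rr {kN}.
$$
It vanishes to second order at the origin. Restricting to $R=0$ and using Proposition \ref{facts} (1) and (4), we get $\me (G)\ge q\, \me (F_k^{Q_0})>2kq\beta +M$.

For real $\chi$ and $T_Q=\op _{\lambda Q}(\chi )$ we have
$$
\nm {T_Q}{\mathscr I_{2k}}^{2k}=\operatorname{Tr}(T_QT_Q^*)^k
=\int _{\rr {kN}}e^{i\lambda F_k^Q}\prod _{j=1}^k\chi (x_j,y_j)\chi (x_{j+1},y_j)\, dZ.
$$
Let $0\le \eta \in C_0^\infty (W)$ be equal to one near the origin. If $\eta$ and $\chi$ have sufficiently small supports, then Lemma \ref{scalarreal}, applied to $G$, gives
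\begin{equation}\label{moment}
\int _W\eta (R)\nm {T_{Q_0+R}}{\mathscr I_{2k}}^{2kq}\, dR\le C\lambda ^{-2kq\beta -M}.
\end{equation}

If $|Q-Q'|\le 1/\lambda$ in $W$, then each derivative of $e^{i\lambda (Q-Q')}$ is uniformly bounded near $\supp \chi$. Hence $\nm {T_Q}{\mathscr I_{2k}}\le C\nm {T_{Q'}}{\mathscr I_{2k}}$ by \eqref{schur}. These $Q'$ fill a ball of volume $c\lambda ^{-M}$, on which $\eta (Q'-Q_0)=1$ when $Q$ is close to $Q_0$ and $\lambda$ is large. So \eqref{moment} implies $\nm {T_Q}{\mathscr I_{2k}}^{2kq}\le C\lambda ^{-2kq\beta}$. For bounded $\lambda$ we use the Hilbert--Schmidt norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may take $X_0=0$ and $\lambda$ large. Choose $L\ge N$ such that
$$
\beta +\frac {2N}{L+1}<\frac {\alpha _k(\fy ,0)}{2k}.
$$
By \eqref{trunc}, Lemma \ref{polyfam} applies to $Q_0=\fy _{[L]}$ with the exponent $\beta +N/(L+1)$. Let $\chi$ and $W_0$ be as in that lemma.

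Take $\eta \in C_0^\infty (\rr N)$ with $\sum _{j\in \mathbf Z^N}\eta (\cdo -j)=1$, and set $\tau =\lambda ^{-1/(L+1)}$. There are $O(\tau ^{-N})$ indices $j$ for which the support of $\eta (\cdo /\tau -j)$ meets $B_\rho (0)$. For these, let $Q_j$ be the Taylor polynomial of degree $L$ of $\psi (\tau j+\cdo )$ at the origin. Then $Q_j\in W_0$, provided that $\rho$ is small. By Taylor's formula, the functions
$$
b_j(Z)=\eta (Z)\exp \big (i\lambda (\psi (\tau j+\tau Z)-Q_j(\tau Z))\big )
$$
are uniformly bounded in $C^{L+1}$. The kernel of $\op _{\lambda \psi}(a)$ is
$$
\sum _ja(X)\, b_j(X/\tau -j)\, \big (\chi e^{i\lambda Q_j}\big )(X-\tau j).
$$
By \eqref{schur} and Lemma \ref{polyfam}, the $\mathscr I_{2k}$ norm of each term is at most $C\tau ^N\lambda ^{-\beta}\nm a{M^{\infty ,1}}$. Summation gives \eqref{mainest}.
\end{proof}

\subsection{The exact exponent for complex phases}\label{ssec2.3}
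The following result shows that nothing is lost in Theorem \ref{mainthm} when the phase comes from a complex polynomial.

\begin{thm}\label{complexthm}
Assume that $\fy$ is a polynomial on $\cc {n_1}\times \cc {n_2}$. Then
$$
\delta _{\mathbf C}(\fy ,X_0)=2\theta (\fy ,X_0).
$$
In particular, $\delta _{\mathbf C}(\fy ,X_0)$ is a Zariski lower semicontinuous function of $(\fy ,X_0)$ when the degree is bounded. If $\fy$ and $X_0$ are real, then $\delta (\fy ,X_0)\ge \delta _{\mathbf C}(\fy ,X_0)/2$.
\end{thm}

\begin{proof}
Let $X_0=0$. For $|\omega |=1$, the function $\psi =\re (\omega \fy )$ is a real polynomial on $\rr {2n_1}\times \rr {2n_2}$. After linear changes of coordinates in each of the two factors, its complexification is
$$
\big (\omega \fy (x,y)+\overline \omega \, \overline \fy (x',y')\big )/2,
$$
where $\overline \fy$ has the conjugate coefficients. Hence $\alpha _k(\psi ,0)=2\alpha _k(\fy ,0)$ by Proposition \ref{facts} (4). Theorem \ref{mainthm} is locally uniform in $\omega$, and the unit circle is compact. It follows that $\delta _{\mathbf C}\ge 2\theta$.

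Conversely, suppose that $T=\op _{\re (\lambda \fy )}(\chi )$ has norm $O(|\lambda |^{-\beta})$, where $\beta >0$ and $\chi =1$ near the origin. Let $A\in C_0^\infty (\cc {kN})$ be supported in a neighbourhood of the origin where all $\chi (x_i,y_j)$ are equal to one. Write $A$ as a Fourier integral. Each exponential is a product of unimodular functions of the single variables $x_j$ and $y_j$. Therefore $\int Ae^{i\re (\lambda F_k^\fy )}\, dZ$ is an absolutely convergent superposition of traces of products, each of which consists of $2k$ factors $T$ or $T^*$ and some unitary operators. Consequently,
$$
\Big |\int Ae^{i\re (\lambda F_k^\fy )}\, dZ\Big |\le C_A\nm T{\mathscr I_2}^2\nmm T^{2k-2}=O(|\lambda |^{-(2k-2)\beta}).
$$
Lemma \ref{scalarcomplex} gives $\alpha _k(\fy ,0)\ge (k-1)\beta$. Letting $k\to \infty$, we get $2\theta \ge \beta$.

Each $\alpha _k$ is lower semicontinuous by Proposition \ref{facts} (2), and hence so is $\theta$. The last assertion follows from Theorem \ref{mainthm}.
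\end{proof}

\subsection{Conditions on one projection}\label{ssec2.4}
We turn to the estimate \eqref{intro1}. Recall that $\gamma (\fy ,X_0)$ is given by \eqref{gammadef}.

\begin{thm}\label{onesided}
Assume that $\fy$ is smooth and real-valued near a compact set $K\subseteq \rr N$, and that $\gamma (\fy ,X)\ge \gamma$ for every $X\in K$. Also assume that $2\le p\le \infty$ and $\ep >0$. Then
$$
\nm {\op _{\lambda \fy}(a)}{\mathscr I_p}\le C\lambda ^{-\gamma (1/2-1/p)+\ep}\nm a{M^{\infty ,1}},\qquad \lambda \ge 1,
$$
for all $a\in M^{\infty ,1}$ supported in $K$.
\end{thm}

Passing to adjoints, one may use $\pi _2$ instead of $\pi _1$. The theorem depends on the following algebraic statement.

\begin{prop}\label{onealg}
Assume that $\fy$ and $X_0=(x_0,y_0)$ are as in Subsection \ref{ssec2.1}, and let $g_k$ be the map with the components
$$
\fy '_x(x_0+x,y_0+y_j)-\fy '_x(x_0+x,y_0+y_{j-1}),\qquad j=2,\dots ,k,
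$$
in the variables $x,y_1,\dots ,y_k$. Then
$$
\alpha _k(\fy ,X_0)\ge \lct (g_k)\quad \text{and}\quad \alpha _k(\fy ,X_0)\ge (k-1)\gamma (\fy ,X_0).
$$
In particular, $\theta (\fy ,X_0)\ge \gamma (\fy ,X_0)/2$.
\end{prop}

\begin{proof}
All three quantities are limits over Taylor polynomials. We may therefore assume that $\fy$ is a polynomial and $X_0=0$. Introduce the linear coordinates
$$
x=x_1,\qquad u_j=x_j-x_1,\quad j=2,\dots ,k.
$$
Then $F_k^\fy$ vanishes for $u=0$, and its part which is linear in $u$ is
$$
H=\sum _{j=2}^k\scal {u_j}{\fy '_x(x,y_j)-\fy '_x(x,y_{j-1})}.
$$
Give $u$ the weight one and the other variables the weight zero. Lemma \ref{degen} (2) shows that $\me (F_k^\fy )\ge \me (H)$, and $\me (H)\ge \lct (g_k)$ by Proposition \ref{facts} (5).

Next restrict $H$ to $x=0$, $y_1=0$. Let $g$ be as in \eqref{gammadef}, and set $v_j=u_j-u_{j+1}$, where $u_{k+1}=0$. Then $v_2,\dots ,v_k$ are new linear coordinates, and the restriction is
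$$
\sum _{j=2}^k\scal {v_j}{g(y_j)}.
$$
The terms depend on disjoint sets of variables. By Proposition \ref{facts} (1), (4) and (5), we conclude that $\me (H)\ge (k-1)\lct (g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onesided}]
By Proposition \ref{onealg}, $\theta (\fy ,X)\ge \gamma /2$ on $K$. The case $p=\infty$ follows from Theorem \ref{mainthm} and a finite partition of unity. The case $p=2$ is obvious, and logarithmic convexity gives the others.
\end{proof}

When $n_1=n_2$, the \emph{multiplicity} of $\pi _1$ at $X_0$ is the codimension in $\mathbf C[[y]]$ of the ideal generated by the Taylor series of the components of $g$ in \eqref{gammadef}.

\begin{cor}\label{multcor}
Assume that $n_1=n_2=n$, $\kappa \ge 1$, and that at every point of $K$ the map $\pi _1$ has corank at most $\kappa$ and multiplicity at most $\mu$. Then Theorem \ref{onesided} applies with
$$
\gamma =n-\kappa (1-\mu ^{-1/\kappa}).
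$$
\end{cor}

\begin{proof}
At points of corank zero the threshold is $n$. Since $\kappa (1-\mu ^{-1/\kappa})$ increases with $\kappa$ and $\mu$, it suffices to consider a point where the corank is $\kappa$ and the multiplicity is $\mu$. By Nakayama's lemma, the ideal is also generated by Taylor polynomials of $g$ of high degree. In suitable holomorphic coordinates it is then generated by $y_1,\dots ,y_{n-\kappa}$ and by $\kappa$ functions of the remaining $\kappa$ variables. The latter functions generate a complete intersection $\mathfrak b$ of codimension $\mu$ in the local ring, so its Samuel multiplicity is $e(\mathfrak b)=\mu$. The inequality $e(\mathfrak b)\lct (\mathfrak b)^\kappa \ge \kappa ^\kappa$ of de Fernex, Ein and Musta\c t\u a \cite{dFEM} now gives
$$
\lct (g)=n-\kappa +\lct (\mathfrak b)\ge n-\kappa +\kappa \mu ^{-1/\kappa}.\qedhere
$$
\end{proof}

\begin{rem}\label{sharpone}
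Let $\fy (x,y)=\scal x{g(y)}$, $g(0)=0$ and $a(0)\neq 0$. By \eqref{knapp},
$$
\nmm {\op _{\lambda \fy}(a)}^2\ge c\, \big |\{ \, y\, ;\, |y|\le c,\ |g(y)|\le 1/\lambda \, \} \big |.
$$
So the exponent in \eqref{intro1} cannot be improved whenever the real and complex integrability exponents of $g$ agree. This happens when $g$ is any holomorphic map, regarded as a real one. It also happens for
$$
g(y)=(y_1^d,\dots ,y_\kappa ^d,y_{\kappa +1},\dots ,y_n),
$$
which shows that Corollary \ref{multcor} is optimal for $\mu =d^\kappa$. For $g(y)=y_1y_2$ we have $\gamma =1$, while the norm is at least $c(\lambda ^{-1}\log \lambda )^{1/2}$. Thus one cannot take $\ep =0$.
\end{rem}

\begin{rem}\label{realfails}
For phases which are linear in $x$, Plancherel's formula shows that the real condition
\begin{equation}\label{realsub}
\big |\{ \, y\, ;\, |y|\le 1,\ |\fy '_x(x,y)-\xi |\le t\, \} \big |\le Ct^\gamma \quad \text{for all}\quad x,\ \xi ,\ t>0,
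\end{equation}
implies the bound $O(\lambda ^{-\gamma /2})$. This fails for general phases. Let $x\in \rr n$, $y=(v,w)\in \rr {n-1}\times \rr {2n}$, and
$$
\fy (x,y)=u^3+|w|^2u,\qquad u=x_1+x_2v_1+\cdots +x_nv_{n-1}.
$$
Then $\fy '_x=(3u^2+|w|^2)(1,v)$. The image of Lebesgue measure under $y\mapsto \xi =\fy '_x(x,y)$ has the density $C(|w|^2/\xi _1)^{n-1}\le C$. So \eqref{realsub} holds with $\gamma =n$.

On the other hand, let $0\le a\in C_0^\infty$ with $a(0)>0$. Then $\int ae^{i\lambda \fy}\, dx$ is an Airy integral in $u$. Its modulus is at least $c\lambda ^{-1/3}$ when $|v|\le c$, $|w|\le c\lambda ^{-1/3}$ and $\lambda$ is large. Hence $\nmm {\op _{\lambda \fy}(a)}\ge c\lambda ^{-(n+1)/3}$, which exceeds $\lambda ^{-n/2}$ by a power of $\lambda$ when $n\ge 3$.
\end{rem}

\subsection{Conditions on both projections}\label{ssec2.5}
In this subsection $n_1=n_2=n$. We give the $2n$ coordinates of $X$ positive rational weights $w_1,\dots ,w_{2n}$, with sum $|w|$. A monomial is called \emph{mixed} if it depends on both $x$ and $y$.

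\begin{thm}\label{twosided}
Assume that $\fy$ is smooth and real-valued near the origin, and that its Taylor series has no mixed monomial of weight less than one. Let $\fy _0$ be the sum of the mixed terms of weight one, and assume that
\begin{equation}\label{finite}
(\fy _0)'_x(0,z)\neq 0\quad \text{and}\quad (\fy _0)'_y(z,0)\neq 0,\qquad z\in \cc n\setminus 0 .
\end{equation}
Then
$$
\delta (\fy ,0)=\theta (\fy ,0)=|w|/2.
$$
\end{thm}

No assumption is made on the zero set of $\det \fy ''_{x,y}$, or on the singularities which occur away from the origin. The polynomial $F_k^{\fy _0}$ never has an isolated critical point. We shall show that it acquires one when the cycle in \eqref{Fk} is closed with a generic twist.

\begin{prop}\label{twoalg}
Assume that $\fy _0$ is a complex linear combination of mixed monomials of weight one, and that \eqref{finite} holds. Then $\alpha _k(\fy _0,0)\ge k|w|-n$ for every $k\ge 2$.
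\end{prop}

\begin{proof}
We write $\fy$ for $\fy _0$. By \eqref{finite}, every variable occurs in $\fy$, so all weights are less than one. The maps $\pi _1$ and $\pi _2$ are therefore weighted homogeneous with positive weights. They vanish only at the origin of $\cc {2n}$. Hence they are proper, and their fibres are finite.

For $t\in (\mathbf C\setminus 0)^n$, let $G_t(Z)$, $Z=(x_1,y_1,\dots ,x_k,y_k)$, be the sum in \eqref{Fk}, but with
$$
x_{k+1}=(t_1x_{1,1},\dots ,t_nx_{1,n}).
$$
Set $\xi =\fy '_x(x_1,y_1)$ and $\xi '=\fy '_x(x_{k+1},y_k)$. The critical points of $G_t$ are given by
\begin{equation}\label{crit}
\begin{aligned}
\fy '_y(x_{j+1},y_j)&=\fy '_y(x_j,y_j), &\quad &1\le j\le k,\\
\fy '_x(x_j,y_j)&=\fy '_x(x_j,y_{j-1}), & &2\le j\le k,\\
\xi _l&=t_l\xi '_l, & &1\le l\le n.
\end{aligned}
\end{equation}
The first two lines show that $(x_1,\xi )$ determines $y_1,x_2,\dots ,y_k,x_{k+1}$ successively, up to finitely many choices. They also show that $Z=0$ if $(x_1,\xi )=0$.

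We claim that $Z=0$ is the only solution for generic $t$. Let $\Sigma$ be an irreducible component of the set of solutions $(t,Z)$ of \eqref{crit}, and suppose that its projection to the $t$-space has dense image. It suffices to prove that $Z=0$ on $\Sigma$.

By Euler's identity, $G_t(Z)=0$ on $\Sigma$. At a generic point of $\Sigma$ the projection is a submersion, and $\partial _ZG_t=0$. Differentiating along $\Sigma$, we get
$$
0=t_l\partial _{t_l}G_t=-x_{1,l}\, \xi _l\quad \text{on}\quad \Sigma ,\qquad 1\le l\le n.
$$
So for each $l$, at least one of the functions $x_{1,l}$ and $\xi _l$ vanishes identically on $\Sigma$. Let $S$ be the set of those $l$ for which the other one does not, and denote that function by $u_l$. We have to show that $S$ is empty.

In the function field of $\Sigma$, the coordinates of $x_1,y_1,\dots ,y_k,x_{k+1}$ are algebraic over $\mathbf C(u_l\, ;\, l\in S)$, by the finiteness noted above. So are the $t_l$ with $l\in S$, because each of them equals $x_{k+1,l}/x_{1,l}$ or $\xi _l/\xi '_l$. These $t_l$ are algebraically independent, and there are as many of them as there are $u_l$. It follows that each $u_l$ is algebraic over $\mathbf C(t)$. Thus $u_l$ takes only finitely many values on a generic fibre of the projection.

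However, $\Sigma$ is invariant under the weighted dilations of $Z$. These fix $t$ and multiply $u_l$ by arbitrary non-zero numbers. Hence $u_l$ vanishes identically, which is a contradiction unless $S$ is empty. The claim follows.

For generic $t$ we now have $\me (G_t)=k|w|$, by Proposition \ref{facts} (6). The difference $G_t-F_k^\fy$ depends only on the $2n$ variables $x_1,y_k$, so its minimal exponent is at most $n$ by Proposition \ref{facts} (3). An application of Lemma \ref{degen} (1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twosided}]
For large $L$, the polynomial $F_k^{\fy _{[L]}}$ is the sum of $F_k^{\fy _0}$ and monomials of weight greater than one. By Lemma \ref{degen} (2) and Proposition \ref{twoalg}, $\alpha _k(\fy ,0)\ge k|w|-n$. Theorem \ref{mainthm} then gives
$$
\delta (\fy ,0)\ge \theta (\fy ,0)\ge |w|/2.
$$
For the opposite inequality, apply \eqref{knapp} to the box $|X_l|\le c\lambda ^{-w_l}$ with $c$ small. This shows that $\nmm {\op _{\lambda \fy}(a)}\ge c'\lambda ^{-|w|/2}$ when $a(0)\neq 0$.
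\end{proof}

\section{Consequences}\label{sec3}

We apply the preceding results to homogeneous polynomials in Subsection \ref{ssec3.1}, to the class $\mathscr I_4$ in Subsection \ref{ssec3.2}, and to operators with frequency variables in Subsection \ref{ssec3.3}.

\subsection{Operators with homogeneous polynomial phases}\label{ssec3.1}
Let $\fy$ be a homogeneous polynomial of degree $d$. By dilation, an estimate for amplitudes supported near the origin then extends to all compactly supported amplitudes. For $n_1=n_2=n$, Theorem \ref{twosided} gives the exponent $n/d$ as soon as the two resultants behind \eqref{finite} are non-zero. For general dimensions we have the following.

\begin{thm}\label{generic}
Assume that $d\ge 3$, and set $\ell =\min (n_1,n_2,N/d)$. Then for all real homogeneous polynomials $\fy$ of degree $d$ outside a countable union of proper algebraic subsets,
$$
c\lambda ^{-\ell /2}\le \nmm {\op _{\lambda \fy}(a)}\le C_\ep \lambda ^{-\ell /2+\ep},\qquad \lambda \ge 1,\quad \ep >0,
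$$
for every compactly supported $a\in M^{\infty ,1}$ with $a(0)\neq 0$.
\end{thm}

\begin{proof}
We may assume that $n_1\le n_2$. The lower bound follows from \eqref{knapp}, applied to the sets $|x|,|y|\le c\lambda ^{-1/d}$ and to the sets $|x|\le c/\lambda$, $|y|\le c$.

For the upper bound it suffices to find one complex homogeneous polynomial of degree $d$ with $\delta _{\mathbf C}(\fy ,0)\ge \ell$. Indeed, by Theorem \ref{complexthm} the sets where $\theta (\fy ,0)>\ell /2-1/q$, $q=1,2,\dots$, are then non-empty and Zariski open. Theorem \ref{mainthm} applies to all real polynomials in their intersection.

For $1\le j\le d-1$, consider
$$
\psi _j(x,y)=\sum _{l=1}^j\big (xy_l^{d-1}-x^{d-1}y_l\big ),\qquad x\in \mathbf C,\quad y\in \cc j.
$$
We claim that
\begin{equation}\label{block}
\delta _{\mathbf C}(\psi _j,0)\ge (1+j)/d .
\end{equation}
For $j=1$ this follows from Proposition \ref{twoalg} and Theorem \ref{complexthm}.

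Let $j\ge 2$. The function $y\mapsto \partial _x\psi _j(x,y)$ is critical only if $y_l^{d-2}=x^{d-2}$ for all $l$. If $(x,y)\neq 0$, such a critical point is non-degenerate. A non-degenerate quadratic form in at least two variables has threshold one, and so has a coordinate function. Hence $\gamma (\psi _j,X)=1$ for all $X\neq 0$. By Proposition \ref{onealg} and Theorem \ref{complexthm}, $\delta _{\mathbf C}(\psi _j,X)\ge 1$ at these points.

Let $0<\beta <(1+j)/d$, so that $\beta <1$, and decompose a smooth amplitude dyadically. After rescaling, the piece where $|X|\approx \rho$ is seen to have norm at most $C\rho ^{1+j}(|\lambda |\rho ^d)^{-\beta}$. The sum over dyadic $\rho \le 1$ is $O(|\lambda |^{-\beta})$, which proves \eqref{block}.

Finally write $\min (n_2,(d-1)n_1)=j_1+\cdots +j_{n_1}$ with $1\le j_i\le d-1$. Let $\fy$ be the sum of $\psi _{j_1},\dots ,\psi _{j_{n_1}}$ in disjoint sets of variables. For product amplitudes the operator is a tensor product, in which the unused $y$-variables contribute a bounded factor. By \eqref{schur} and \eqref{block}, $\delta _{\mathbf C}(\fy ,0)\ge \sum _i(1+j_i)/d=\ell$.
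\end{proof}

\subsection{Trace ideal estimates without loss in the exponent}\label{ssec3.2}
Let $n_1=n_2=n$ and $h=\det \fy ''_{x,y}$. When $h$ has no zeros, the $\mathscr I_p$ norm of \eqref{fintop} is $O(\lambda ^{n/p-n/2})$ for $p\ge 2$. For $p\le 4$ this exponent survives under a much weaker condition.

\begin{thm}\label{fourthm}
Assume that $\fy$ is smooth and real-valued near a compact set $K\subseteq \rr {2n}$, and that $\lct (h(X+\cdo ))\ge 1$ for every $X\in K$. Then
$$
\nm {\op _{\lambda \fy}(a)}{\mathscr I_p}\le C_\ep \lambda ^{n/p-n/2+\ep}\nm a{M^{\infty ,1}},\qquad 2\le p\le 4,\quad \supp a\subseteq K.
$$
\end{thm}

\begin{proof}
By Theorem \ref{mainthm} with $k=2$, Proposition \ref{onealg} and logarithmic convexity, it suffices to show that
$$
\lct (g_2)\ge n\min (1,\lct (h))
$$
at the origin. Passing to Taylor polynomials, we may assume that $\fy$ is a polynomial and $h\neq 0$.

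Let $0<c<\min (1,\lct (h))$, and let $U=U_1\times U_2$ be a polydisc around the origin on which $|h|^{-2c}$ is integrable. The image under $\pi _1$ of Lebesgue measure on $U$ has the density
$$
D(x,\xi )=\sum _{y\in U_2,\ \fy '_x(x,y)=\xi}|h(x,y)|^{-2},\qquad x\in U_1 .
$$
By B\'ezout's theorem the number of terms is bounded almost everywhere. Hence $\int D^{1+c}\le C\int _U|h|^{-2c}<\infty$.

Let $D_t$ be the convolution of $D$, in the variable $\xi$, with the characteristic function of the ball of radius $t$ in $\cc n$. Then $D_t\le |U_2|$. The measure of the subset of $U_1\times U_2\times U_2$ where $|g_2|\le t$ is therefore
$$
\int DD_t\le C\int DD_t^c\le C\nm D{L^{1+c}}\nm {D_t}{L^{1+c}}^c\le C't^{2nc},
$$
by the inequalities of H\"older and Young. Thus $\lct (g_2)\ge nc$.
\end{proof}

\begin{rem}
The hypothesis holds when $X\mapsto \fy ''_{x,y}(X)$ is transversal to the manifolds of matrices of constant rank. By Thom's transversality theorem this is true for generic $\fy$. In fact, at a point of corank $\kappa$, the function $h$ is then a unit times the determinant of a $\kappa \times \kappa$ matrix of independent coordinates, and this determinant has threshold one. The range $p\le 4$ cannot be extended, since for $\fy =xy^2$ and $a(0)\neq 0$ already the operator norm is at least $c\lambda ^{-1/4}$.
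\end{rem}

\subsection{Fourier integral operators with homogeneous phases}\label{ssec3.3}
Let $\Omega _j$ be manifolds of dimensions $n_j$, and let
$$
\mathcal C\subseteq (T^*\Omega _1\setminus 0)\times (T^*\Omega _2\setminus 0)
$$
be a homogeneous canonical relation, closed in $T^*(\Omega _1\times \Omega _2)\setminus 0$, with projections $\pi _j$ to $T^*\Omega _j$. We use the classes $I^m(\mathcal C)$ of \cite[Chapter XXV]{H2}. For $P\in \mathcal C$ we set
$$
\gamma (P)=\lct (\pi _1-\pi _1(P))-n_1,
$$
computed in local coordinates centred at $P$.

If $n_1=n_2$ and the projections have corank $\kappa$ at $P$, then their second derivatives induce quadratic maps from $\operatorname{Ker}d\pi _j$ to $\operatorname{Coker}d\pi _j$. We call $P$ a \emph{two-sided quadratic point} if neither of these maps has a non-zero complex root. For $\kappa =1$ this means that both projections are folds.

\begin{thm}\label{sobolev}
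Assume that $T\in I^m(\mathcal C)$ has a compactly supported kernel. Then $T$ is continuous from $H^s$ to $H^{s-m-\sigma}$ for every real $s$, in each of the following cases:
\begin{enumerate}
\item $\gamma (P)\ge \gamma$ on $\mathcal C$, and $\sigma >N/4-\gamma /2$;
\item $n_1=n_2$, the projection $\pi _1$ has corank at most $\kappa$ and multiplicity at most $\mu$ everywhere, and $\sigma >\kappa (1-\mu ^{-1/\kappa})/2$;
\item $n_1=n_2$, $\sigma >\kappa /6$, and $T$ is microlocally supported in a sufficiently small conic neighbourhood of a two-sided quadratic point of corank $\kappa$.
\end{enumerate}
Moreover, if $n_1=n_2=n$ and $\det d\pi _1$ has threshold at least one everywhere, then $T\in \mathscr I_p$ when $2\le p\le 4$ and $m<-n/p$.
\end{thm}

\begin{proof}
We use the standard reduction to \eqref{fintop} (cf. \cite{GS1,GS4}). After a microlocal partition of unity, and up to a smooth kernel, $T$ has the kernel
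$$
\int _{\rr M}e^{i\phi (x,y,\zeta )}b(x,y,\zeta )\, d\zeta ,
$$
where $\phi$ is a non-degenerate phase function and $b$ is a symbol of order $m+N/4-M/2$. Decompose dyadically where $|\zeta |\approx \lambda$. Since $\mathcal C$ avoids both zero sections, each piece maps frequencies of size $\lambda$ to frequencies of size $\lambda$, up to rapidly decreasing errors.

The tangent space of $\mathcal C$ at a given point is transversal to one of the coordinate Lagrangian planes. Hence, after unitary partial Fourier transforms at the scale $\lambda$ in some of the $x$- and $y$-variables, $\mathcal C$ is locally of the form $\{ (x,\fy '_x,y,-\fy '_y)\}$. By stationary phase the dyadic piece becomes
$$
\lambda ^{m+N/4}\op _{\lambda \fy}(a_\lambda ),
$$
modulo rapidly decreasing errors, with $a_\lambda$ bounded in $C_0^\infty$. The partial Fourier transforms compose $\pi _1$ and $\pi _2$ with linear isomorphisms, so they do not affect the hypotheses. At the point $X_0$ corresponding to $P$, the components of $\pi _1-\pi _1(P)$ generate the same ideal as $x-x_0$ and the map $g$ in \eqref{gammadef}. Thus $\gamma (P)=\gamma (\fy ,X_0)$.

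Summing over dyadic $\lambda$, we obtain (1) from Theorem \ref{onesided}, (2) from Corollary \ref{multcor}, and the last assertion from Theorem \ref{fourthm}.

In case (3), take $X_0=0$ and choose linear coordinates $x=(x',x'')$, $y=(y',y'')$ in $\rr {n-\kappa}\times \rr \kappa$ such that the mixed quadratic part of $\fy$ is $\scal {x'}{y'}$. Give $x',y'$ the weight $1/2$ and $x'',y''$ the weight $1/3$. Then there are no mixed terms of weight less than one, and
$$
\fy _0=\scal {x'}{y'}+\scal {x''}{q_1(y'')}+\scal {y''}{q_2(x'')}.
$$
Up to constant factors, $q_1$ and $q_2$ are the quadratic maps induced by $\pi _1$ and $\pi _2$. So \eqref{finite} holds, and Theorem \ref{twosided} gives
$$
\delta (\fy ,0)=\frac {n-\kappa}2+\frac \kappa 3=\frac n2-\frac \kappa 6 .
$$
Summation over dyadic $\lambda$ yields (3).
\end{proof}

\end{document}
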